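\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}

\title{Polynomial Lower Bounds for Additive and for Fast Distance Labeling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a distance labeling, every node of a graph receives a bit string, and the distance between two nodes has to be estimated from their two strings alone. We prove unconditional lower bounds for labelings with additive error and for labelings with small decoding time.

We show that additive error $2$, and indeed any error $n^{o(1)}$, requires labels of $n^{2/3-o(1)}$ bits in general graphs. The previous bound, from 2001, was $\Omega(\sqrt n)$. The new bound also holds for estimates as coarse as $(3d+3)/2$ at distance $d$. There a hub labeling matches it, so the optimal exponent for this stretch is exactly $2/3$.

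We then show that labels shorter than about $\sqrt n$ bits cannot be decoded faster than two-party communication allows. Consequently, a natural class of sparse graphs with hub labels of polylogarithmic size needs $\Omega(\sqrt n/\log n)$ bits for constant decoding time. The same theorem gives polynomial lower bounds on decoding time.

Finally, when many graphs are labeled together, the optimal size per graph is $n^{2/3\pm o(1)}$ for constant additive error and $\widetilde\Theta(\sqrt m)$ for exact distances in graphs with $m$ edges. Thus no argument that adds up over independent instances can improve either exponent.
\end{abstract}

\section{Introduction}

A distance labeling scheme~\cite{GPPR} stores the metric of a graph in pieces, one per node, so that a query about $u$ and $v$ involves only the pieces of $u$ and $v$. Its two main costs are the \emph{size} $L$, the length of the longest label, and the \emph{decoding time} $T$. Unless stated otherwise, graphs are undirected and unweighted, with $n$ nodes and distance function $\delta$. The most common design is the hub labeling~\cite{CHKZ}. Node $u$ keeps its distances to a set $S(u)$ of hubs, and the decoder reports
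\begin{equation}\label{eq:hub}
\delta'(u,v)=\min_{w\in S(u)\cap S(v)}\bigl(\delta(u,w)+\delta(w,v)\bigr).
\end{equation}

Exact labels for general graphs have $\Theta(n)$ bits. Gawrychowski, Kosowski and Uzna\'nski~\cite{GKU} used hubs to obtain $o(n)$ bits in two situations: for exact distances in sparse graphs, and for additive error $2$ in general graphs. In both, the saving is at most logarithmic, and it shrinks as the decoder gets faster. This raises two questions. How much can additive error save? And to what extent does a fast decoder force long labels?

For the first question, the known lower bound was $\Omega(\sqrt n)$, the same as for exact distances in sparse graphs. For the second, the main evidence was conditional. The set intersection conjecture of P\u{a}tra\c{s}cu and Roditty~\cite{PR} predicts that constant-time queries need nearly quadratic total space, even when a query only has to intersect two sets of polylogarithmic size.

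In this work we raise the exponent in the first question from $1/2$ to $2/3$. For the second, we prove without any conjecture that fast set intersection needs labels of about $\sqrt n$ bits. We also give upper bounds which delimit what can be gained by counting, the method behind the known size lower bounds.

We do not determine the optimal size of a $2$-additive labeling of a single graph, which now lies between $n^{2/3-o(1)}$ and $n^{1-o(1)}$. Nor do we narrow the gap between $\sqrt n$ and $n^{1-o(1)}$ for exact distances in a single unweighted sparse graph.

\subsection{Related Work}

\paragraph{Distance Labelings.}
The $\Omega(\sqrt n)$ bound for sparse graphs is due to Gavoille et al.~\cite{GPPR}. It comes from counting the distance matrices that can occur on a small set of terminals, and we use the same principle. For additive error $r\ge2$ in general graphs, Gavoille, Katz, Katz, Paul and Peleg~\cite{GKKPP} proved $\Omega(\sqrt{n/r})$. This is the bound quoted in~\cite{AGHP,KKR}, and we know of no improvement. Sublinear upper bounds appear in~\cite{GKU,ADKP}. Near-linear lower bounds are known for hub labelings, and for arbitrary labelings under the assumption that the Sum-Index problem needs near-linear communication~\cite{KUV,KKR}.

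\paragraph{Additive Spanners.}
Abboud and Bodwin~\cite{AB} proved that any representation of a graph with additive error $n^{o(1)}$ needs $n^{4/3-o(1)}$ bits. Dividing by $n$ gives only $n^{1/3-o(1)}$ bits per label. The graphs of Section~\ref{sec:additive} are theirs, in the layered form of Abboud, Bodwin and Pettie~\cite{ABP}. We add two things. The first is the observation that all the information must pass through the labels of $n^{2/3+o(1)}$ terminals. The second is a choice of path lengths that produces the gap $\ell^2$ versus $\ell^2+2\ell$ for every $\ell\ge2$. The smallest case, $4$ versus $8$, is the one that meets an upper bound.

\paragraph{Distance Oracles and Decoding Time.}
The cell-probe bound of Sommer, Verbin and Yu~\cite{SVY} gives space $n^{1+\Omega(1/T)}$ for constant stretch, which says little once $T\ge\log n$. Stronger bounds are conditional~\cite{PR}, or apply to decoders that combine a bounded number of stored distances~\cite{KR}. In~\cite{GPPR} there are specially constructed families in which short labels need exponential decoding time. The difficulty there is computational, since the optimal labels fit in a constant number of words. Our bound counts only the words read and allows arbitrary computation.

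\subsection{Our Results and Organization of the Paper}

Section~\ref{sec:prelim} fixes the model and recalls two classical tools.

In Section~\ref{sec:additive} we prove that $r$-additive labels need $n^{2/3}/2^{\bigo(\sqrt{\log n\log r})}$ bits. The proof uses the guarantee of the scheme at one distance only. For example, $n^{2/3-o(1)}$ bits are needed merely to tell distance $4$ from distance at least $8$.

In Section~\ref{sec:time} we turn any labeling with short labels and a fast decoder into a cheap two-party protocol. We apply this to a class of graphs with at most $2n$ edges and hub sets of size $\bigo(s^2)$. Every scheme for this class with stretch below $2$ has $L=\Omega(\sqrt{n/s})$ or $T=\Omega(s/\log n)$.

Section~\ref{sec:upper} contains the upper bounds. A hub labeling shows that the exponent $2/3$ is optimal for a range of stretch functions. A coding scheme shows that it is optimal for additive error when many graphs are labeled together. The same scheme shows that, for a single graph with $m$ edges and weights up to $W\to\infty$, the optimal size of exact labels is $\Theta(\sqrt m\log W)$.

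\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation and Conventions.}
Logarithms are binary, $[n]=\{1,\dots,n\}$, and $\widetilde\Theta$ hides factors polylogarithmic in $n$. We write $B_u(\rho)$ for the set of nodes within distance $\rho$ of $u$. A scheme has \emph{stretch} $f$ if its estimates satisfy $\delta\le\delta'\le f(\delta)$ for all pairs of distinct nodes. It is \emph{$r$-additive} if $f(d)=d+r$. Graphs may be disconnected, and the answer across components is $\infty$. Allowing this changes the label size only by the $\bigo(\log n)$ bits of a component identifier.

The decoder is deterministic. It may depend on the class of graphs and on $n$, but not on the graph. We assume that all labels have exactly $L$ bits, which padding achieves with $\bigo(\log n)$ extra bits and constant extra time. In time $T$, the decoder adaptively reads at most $T$ words of $\lceil\log n\rceil$ bits from the two labels. All other computation is free.

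A \emph{$q$-fold scheme} receives $q$ graphs on the node set $[n]$ and gives each node one label. From two labels it must estimate the distance in each of the $q$ graphs. The \emph{amortized size} of a labeling problem is the infimum of $L/q$ over all $q$ and all $q$-fold schemes.

\paragraph{Average-Free Sets.}
The following is Behrend's construction~\cite{Behrend}.

\begin{lemma}\label{lem:behrend}
Let $\ell\ge2$ and $M,k\ge1$ be integers, and let $p=(\ell M)^k$. There is a set $A\subseteq\Z_p$ with $|A|\ge M^k/(kM^2)$ such that, for $1\le j\le\ell$ and $a,a_1,\dots,a_j\in A$, the equation $a_1+\dots+a_j=ja$ implies $a_1=\dots=a_j=a$.
\end{lemma}

\begin{proof}
The squared Euclidean norm takes at most $kM^2$ values on $\{0,\dots,M-1\}^k$. Take the vectors with the most frequent value and read them as numbers in base $\ell M$. Adding up to $\ell$ of them causes no carry, so the equation holds for the vectors as well. Then $\sum_i\|a_i-a\|^2=2j\|a\|^2-2\langle ja,a\rangle=0$.
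\end{proof}

\paragraph{Communication and Information.}
We need the hardness of set intersection under a product distribution.

\begin{theorem}[Babai, Frankl and Simon~\cite{BFS}]\label{thm:bfs}
There are constants $\varepsilon_0,c_0>0$ such that the following holds for all $s\ge2$. If Alice and Bob receive independent, uniformly random $s$-element subsets of $[s^2]$, then every deterministic protocol that decides whether the sets intersect with error probability at most $\varepsilon_0$ exchanges at least $c_0s$ bits in the worst case.
\end{theorem}

We also use a standard consequence of the chain rule for mutual information. If $Z_1,\dots,Z_k$ are independent given $C$, and $R$ is a string of $b$ bits, then
\begin{equation}\label{eq:info}
\sum_{h=1}^k I(Z_h;R\mid C)\le I(Z_1,\dots,Z_k;R\mid C)\le b.
\end{equation}

\section{Additive Distance Labeling in General Graphs}\label{sec:additive}

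Our goal in this section is the following theorem.

\begin{theorem}\label{thm:additive}
Let $2\le\ell\le n$ be integers and let $f(\ell^2)<\ell^2+2\ell$. Every labeling scheme with stretch $f$ for graphs on $n$ nodes has size at least
\[
n^{2/3}\big/2^{\bigo(\sqrt{\log n\log\ell})}.
\]
The same bound holds for the amortized size.
\end{theorem}

We build a graph with $\bigo(\ell^2p^3)$ nodes, of which $2p^2$ are terminals. Almost $p^4$ pairs of terminals can be made close or far, independently of each other. Let $p$ and $A$ be as in Lemma~\ref{lem:behrend}; the parameters $M$ and $k$ are chosen at the end.

\paragraph{Definition of the Routes.}
We start from a directed graph $D$ on the points $(i,x)$ with $0\le i\le\ell+1$ and $x\in\Z_p^2$. For $1\le i\le\ell+1$, $x\in\Z_p^2$ and $a\in A$, there is an arc \emph{of step $i$} from $(i-1,x)$ to
\[
(i,\,x+(a,0))\ \text{ if $i$ is odd},\qquad (i,\,x+(0,a))\ \text{ if $i$ is even}.
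\]
Points with $i=0$ are \emph{sources}, points with $i=\ell+1$ are \emph{sinks}, and both are \emph{terminals}. For $x\in\Z_p^2$ and $a,b\in A$, the \emph{route} $\pi(x,a,b)$ starts at $(0,x)$ and continues to a sink, using $a$ in every odd step and $b$ in every even step. There are $p^2|A|^2$ routes.

\begin{lemma}\label{lem:routes}
Every route is the only directed path in $D$ between its endpoints. Two consecutive arcs lie on at most one route.
\end{lemma}

\begin{proof}
The number $j$ of odd steps is between $1$ and $\ell$. A path with the same endpoints as $\pi(x,a,b)$ has odd increments satisfying $a_1+\dots+a_j=ja$, so they all equal $a$. The even steps are handled in the same way. For the second claim, two consecutive arcs determine $a$, $b$ and a point of the route, and hence also $x$.
\end{proof}

\paragraph{Definition of the Graph.}
For a set $\Pi$ of routes, the undirected graph $G_\Pi$ is built as follows.
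\begin{enumerate}
\item Every terminal is a node. Every arc $e$ of $D$ gives a separate path $P_e$ on $\ell-1$ new nodes, with a first and a last node. These two coincide if $\ell=2$.
\item A source is adjacent to the first node of $P_e$ for every arc $e$ leaving it. A sink is adjacent to the last node of $P_e$ for every arc $e$ entering it.
\item If $e'$ directly follows $e$ on a route of $\Pi$, the last node of $P_e$ is adjacent to the first node of $P_{e'}$.
\end{enumerate}
The number of nodes is $2p^2+(\ell^2-1)p^2|A|\le2\ell^2p^3$.

We call the edges of items 2 and 3 \emph{junctions}. Each junction \emph{belongs} to a point of $D$: to the terminal in item 2, and to the common point of $e$ and $e'$ in item 3.

Put the sources in layer $0$ and the sinks in layer $\ell^2$. For an arc $e$ of step $i$, put the nodes of $P_e$, in order, in layers $(i-1)(\ell-1)+1,\dots,i(\ell-1)$. Then every edge joins two consecutive layers.

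\paragraph{Computing $\delta(u,v)$.}
The distance between the ends of a route reveals whether it is in $\Pi$.

\begin{lemma}\label{lem:gap}
Let $\pi$ be a route from $u$ to $v$. In $G_\Pi$, we have $\delta(u,v)=\ell^2$ if $\pi\in\Pi$, and $\delta(u,v)\ge\ell^2+2\ell$ otherwise.
\end{lemma}

\begin{proof}
Call a step of a path \emph{backward} if it goes to a lower layer. A path from $u$ to $v$ with $j$ backward steps has length $\ell^2+2j$. If $\pi\in\Pi$, following $\pi$ gives a path with $j=0$. Now let $\pi\notin\Pi$, and let $P$ be any path from $u$ to $v$. We show that $j\ge\ell$.

List the junctions of $P$ in order. The first belongs to $u$ and the last to $v$. Consider two successive junctions in the list that belong to different points, first $y$ and then $y'$. They do not meet at a terminal, because all edges at a terminal belong to that terminal. So between them $P$ stays in a single path $P_e$. A junction incident to $P_e$ either belongs to the tail of $e$ and joins the first node of $P_e$ to the layer below, or belongs to the head of $e$ and joins the last node to the layer above. Hence $y$ and $y'$ are the two ends of $e$, and $P$ traverses all of $P_e$.

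Suppose that, for some such pair, $y$ is the head of $e$. Then both junctions and the $\ell-2$ edges of $P_e$ are backward steps, so $j\ge\ell$.

Otherwise every change of point follows an arc from its tail to its head. These arcs form a directed path from $u$ to $v$, which is $\pi$ by Lemma~\ref{lem:routes}. For each of the $\ell$ pairs $e,e'$ of consecutive arcs of $\pi$, the path $P$ therefore contains a subpath from the last node of $P_e$ to the first node of $P_{e'}$, and these subpaths are edge-disjoint. The ends of such a subpath lie in consecutive layers. They are not adjacent, since the only route through $e$ and $e'$ is $\pi\notin\Pi$. So each subpath contains a backward step, and again $j\ge\ell$.
\end{proof}

\paragraph{Size of the Scheme.}
Suppose that $2\ell^2p^3\le n$, and pad $G_\Pi$ with isolated nodes. By Lemma~\ref{lem:gap}, a route is in $\Pi$ exactly when the estimate for its endpoints is below $\ell^2+2\ell$. Thus the labels of the $2p^2$ terminals determine $\Pi$. In a $q$-fold scheme they determine $q$ arbitrary sets of routes. It follows that $2p^2L\ge qp^2|A|^2$, that is,
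\begin{equation}\label{eq:count}
L/q\ge|A|^2/2.
\end{equation}

It remains to choose the parameters. Let
\[
\lambda=\sqrt{\log n\log\ell},\qquad
k=\Bigl\lceil\sqrt{\log n/\log\ell}\,\Bigr\rceil,\qquad
M=\Bigl\lfloor\frac1\ell\Bigl(\frac{n}{2\ell^2}\Bigr)^{1/(3k)}\Bigr\rfloor .
\]
Then $k\log\ell\le2\lambda$ and $(\log n)/k\le\lambda$. If $M=0$, then $n<2\ell^{3k+2}=2^{\bigo(\lambda)}$. For a large enough implicit constant the claimed bound is then at most $1/2$, and it holds because two labels must distinguish an edge from two isolated nodes. If $M\ge1$, then $2\ell^2p^3\le n$ and $M^2\le2^\lambda$. Rounding down loses a factor of at most $2$ in $M$, so
\[
|A|\ge\frac{M^k}{kM^2}\ge\frac{(n/(2\ell^2))^{1/3}}{(2\ell)^k\,k\,2^\lambda}=\frac{n^{1/3}}{2^{\bigo(\lambda)}}.
\]
Together with~\eqref{eq:count}, this proves Theorem~\ref{thm:additive}.\qed

\medskip
Taking $\ell=\lfloor r/2\rfloor+1$, so that $2\ell>r$, we obtain the bound for additive error.

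\begin{corollary}\label{cor:additive}
For $2\le r\le n$, every $r$-additive distance labeling scheme for general graphs has size at least $n^{2/3}/2^{\bigo(\sqrt{\log n\log r})}$. For $r=n^{o(1)}$ this is $n^{2/3-o(1)}$.
\end{corollary}

\section{Decoding Time in Sparse Graphs}\label{sec:time}

\subsection{From Labels to Protocols}

Two players, each holding one label, can simulate a decoder by announcing the words it reads. This does not yet give a protocol for the underlying problem. A label may depend on the whole graph, including the other player's input, so neither player can compute it alone.

We show that short labels can nevertheless be \emph{sampled} separately, once the labels of about $\sqrt N$ other nodes have been made public. Here $N$ is the number of nodes on each side. Removing correlation by conditioning on a random sample is the idea behind correlation rounding~\cite{RT} and the de Finetti theorems of Brand\~ao and Harrow~\cite{BH}. In our setting the sample also leaks information about the inputs, and the two effects balance at $\sqrt N$.

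\begin{lemma}\label{lem:lift}
Let $F:\mathcal X\times\mathcal Y\to\{0,1\}$, where $\mathcal X$ and $\mathcal Y$ are finite, and let $N\ge6$. Let $\mathcal D:\{0,1\}^L\times\{0,1\}^L\to\{0,1\}$ have a deterministic two-party protocol with at most $\kappa$ bits. Suppose that for all $x_1,\dots,x_N\in\mathcal X$ and $y_1,\dots,y_N\in\mathcal Y$ there are $L$-bit strings $U_1,\dots,U_N,V_1,\dots,V_N$ with
\[
\mathcal D(U_i,V_j)=F(x_i,y_j)\qquad\text{for all }i,j\in[N].
\]
Then, under every product distribution $\mu\times\nu$, the function $F$ has a deterministic protocol with at most $\kappa$ bits and error probability at most $8L/\sqrt N$.
\end{lemma}

\begin{proof}
Fix a choice of strings for every tuple of inputs. Draw $x_1,\dots,x_N$ from $\mu$ and $y_1,\dots,y_N$ from $\nu$, all independently. Let $k=\lceil\sqrt N\rceil\le N/2$. Independently of the inputs and of each other, draw a uniform index $i\in[N]$ and a uniform sequence $j_1,\dots,j_k$ of distinct indices. Write
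\[
X=(x_i,U_i),\qquad Y_t=(y_{j_t},V_{j_t}),\qquad Y_{\le t}=(Y_1,\dots,Y_t).
\]

\emph{The sample says little about $x_i$.}
Let $C=(y_1,\dots,y_N,j_1,\dots,j_k)$ and $R=(V_{j_1},\dots,V_{j_k})$. The variable $x_i$ is independent of $(i,C)$, and $Y_{\le k}$ is a function of $(C,R)$. By~\eqref{eq:info},
\begin{equation}\label{eq:leakx}
I(x_i;Y_{\le k})\le I(x_i;R\mid i,C)=\frac1N\sum_{h=1}^NI(x_h;R\mid C)\le\frac{kL}N.
\end{equation}

\emph{The sample says little about the next $y$.}
Fix $0\le t<k$. Now let $C=(j_1,\dots,j_t,y_{j_1},\dots,y_{j_t})$ and $R=(V_{j_1},\dots,V_{j_t})$. Given $C$, the remaining $N-t$ inputs $y_h$ are independent with law $\nu$. The index $j_{t+1}$ is uniform among their indices and independent of the inputs and of $R$. Applying~\eqref{eq:info} for each value of $C$ gives
\begin{equation}\label{eq:leaky}
I(y_{j_{t+1}};Y_{\le t})\le I(y_{j_{t+1}};R\mid j_{t+1},C)\le\frac{tL}{N-t}\le\frac{2kL}N.
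\end{equation}

\emph{Some prefix of the sample removes the correlation.}
The chain rule and~\eqref{eq:leakx} give
\[
\sum_{t=0}^{k-1}I(X;Y_{t+1}\mid Y_{\le t})=I(X;Y_{\le k})\le I(x_i;Y_{\le k})+L\le2L.
\]
We fix $t$ such that
\begin{equation}\label{eq:corr}
I(X;Y_{t+1}\mid Y_{\le t})\le2L/k.
\end{equation}

\emph{The protocol.}
Let $P$ be the law of $(Z,x,U,y,V)=(Y_{\le t},x_i,U_i,y_{j_{t+1}},V_{j_{t+1}})$. Alice receives $x\sim\mu$ and Bob independently receives $y\sim\nu$. They draw $Z$ from its marginal under $P$ using public coins. Alice privately draws $U$ from $P(\,\cdot\mid x,Z)$, and Bob privately draws $V$ from $P(\,\cdot\mid y,Z)$. If a conditional law is undefined, the player takes an arbitrary string. Then they compute $\mathcal D(U,V)$ with $\kappa$ bits.

The five variables in this protocol have the law
\[
Q(Z,x,U,y,V)=P(Z)\,\mu(x)\,\nu(y)\,P(U\mid x,Z)\,P(V\mid y,Z).
\]
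On the support of $P$ we have
\[
\frac PQ=\frac{P(x\mid Z)}{\mu(x)}\cdot\frac{P(y\mid Z)}{\nu(y)}\cdot\frac{P(x,U,y,V\mid Z)}{P(x,U\mid Z)\,P(y,V\mid Z)}.
\]
The expected logarithms of the three factors under $P$ are mutual informations, bounded by~\eqref{eq:leakx}, \eqref{eq:leaky} and~\eqref{eq:corr}, respectively. Since $\sqrt N\le k\le2\sqrt N$,
\[
\eta:=\mathbb E_P\log\frac PQ\le\frac{3kL}N+\frac{2L}k\le\frac{8L}{\sqrt N}.
\]
The answer is correct on the entire support of $P$. By Jensen's inequality, this support has $Q$-probability $\mathbb E_P[Q/P]\ge2^{-\eta}\ge1-\eta$. Fixing the best outcome of all coins makes the protocol deterministic.
\end{proof}

\subsection{Graphs with Small Hub Sets}

Let $\mathcal S(n,s)$ be the class of graphs with $n$ nodes and at most $2n$ edges that become a disjoint union of stars after the deletion of $s^2$ nodes. A single node counts as a star.

These graphs have small exact hub labelings. Let $S(u)$ consist of the deleted nodes, $u$ itself, and the center of the star of $u$, if there is one. A shortest path between distinct nodes either meets a deleted node or stays in one star and contains its center. So~\eqref{eq:hub} is exact, with size $\bigo(s^2\log n)$ and decoding time $\bigo(s^2)$.

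\begin{theorem}\label{thm:time}
There is a constant $c>0$ such that, for all $s\ge2$ and $n\ge12s^2$, every distance labeling scheme for $\mathcal S(n,s)$ that is exact, or has stretch $f$ with $f(4)<8$, satisfies
\[
L\ge c\sqrt{n/s}\qquad\text{or}\qquad T\ge c\,s/\log n.
\]
\end{theorem}

\begin{proof}
Let $N=\lfloor(n-s^2)/(2s+2)\rfloor$, so that $N\ge n/(4s)\ge6$. Let $x_1,\dots,x_N,y_1,\dots,y_N$ be any $s$-element subsets of $[s^2]$. Create a node for each of these $2N$ sets and for each element of $[s^2]$. Join each set to each of its elements by a separate path of length $2$, and pad with isolated nodes. The graph has $4Ns\le2n$ edges, and deleting the elements leaves stars. Hence it is in $\mathcal S(n,s)$.

The nodes of $x_i$ and $y_j$ are at distance $4$ if the sets intersect, and at distance at least $8$ otherwise. Let $\mathcal D$ run the decoder and test whether the estimate is below $8$. Each address read by the decoder is determined by the words read before it. So $\mathcal D$ has a protocol with $T\lceil\log n\rceil$ bits.

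By Lemma~\ref{lem:lift}, intersection of random sets has a protocol of the same length with error at most $8L/\sqrt N$. Theorem~\ref{thm:bfs} gives $8L/\sqrt N>\varepsilon_0$ or $T\lceil\log n\rceil\ge c_0s$.
\end{proof}

Choosing $s=\lceil\log^2n\rceil$ and $s=\lceil n^{1/6}\rceil$ gives two instances of the tradeoff.

\begin{corollary}
There is a class of sparse graphs with exact hub labels of $\bigo(\log^5n)$ bits for which decoding time $o(\log n)$ requires labels of $\Omega(\sqrt n/\log n)$ bits. There is also a class with exact hub labels of $\bigo(n^{1/3}\log n)$ bits for which labels of $o(n^{5/12})$ bits require decoding time $\Omega(n^{1/6}/\log n)$.
\end{corollary}

\section{Matching Upper Bounds}\label{sec:upper}

In this section the decoding time is unrestricted.

\subsection{A Single Graph}\label{sec:single}

We use the familiar combination of landmarks and small neighborhoods from distance oracles~\cite{TZ,AG}.

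\begin{lemma}\label{lem:hubs}
General graphs have a hub labeling with stretch $d+2\lceil d/4\rceil$ and size $\bigo(n^{2/3}\log^2n)$.
\end{lemma}

\begin{proof}
Let $\tau=\lceil n^{1/3}\rceil$. Let $\Gamma(x)$ consist of the $\tau$ nodes closest to $x$, including $x$, or of the whole component of $x$ if that is smaller. By random sampling, some set $R$ of $\bigo((n/\tau)\log n)$ nodes meets every $\Gamma(x)$ of size $\tau$. Take
\[
S(u)=R\cup\bigcup_{x\in\Gamma(u)}\Gamma(x),
\]
and store each hub with its distance in $\bigo(\log n)$ bits.

Let $\delta(u,v)=d$ and $\rho=\lceil d/4\rceil$. On a shortest path choose nodes $u=x_0,x_1,\dots,x_4=v$ with consecutive distances at most $\rho$. If $|B_{x_i}(\rho)|\ge\tau$ for some $i$, this ball contains $\Gamma(x_i)$ and hence a node of $R$. That hub gives an estimate of at most $d+2\rho$. Otherwise $B_{x_i}(\rho)\subseteq\Gamma(x_i)$ for all $i$. Then $x_2\in S(u)\cap S(v)$ and the estimate is exact.
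\end{proof}

\begin{theorem}
Let $\alpha\ge3/2$, $\alpha+\beta\ge3$ and $4\alpha+\beta<8$; for example, $\alpha=\beta=3/2$. The optimal size of a labeling scheme for general graphs with stretch $\alpha d+\beta$ is $n^{2/3\pm o(1)}$.
\end{theorem}

\begin{proof}
For $d\ge1$ we have $d+2\lceil d/4\rceil\le(3d+3)/2\le\alpha d+\beta$, so Lemma~\ref{lem:hubs} applies. The lower bound is Theorem~\ref{thm:additive} with $\ell=2$.
\end{proof}

\subsection{Many Graphs and Large Weights}

The next lemma is the coded caching scheme of Maddah-Ali and Niesen~\cite{MN}, with entire instances in the role of cached packets. One queried node acts as the server and the other as a user.

\begin{lemma}\label{lem:coding}
Let $\mathcal F$ be a family, known to the decoder, of at most $2^H$ functions $[n]\times[n]\to\{0,1\}^b$. Let $0\le t\le n$ and $q=\binom nt$. For any $q$ functions from $\mathcal F$, the elements of $[n]$ can be given labels of at most
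\[
q\Bigl(\frac{Ht}n+\frac{bn}{t+1}\Bigr)+\lceil\log n\rceil
\]
bits, so that the labels of $u$ and $v$ determine all $q$ values at $(u,v)$.
\end{lemma}

\begin{proof}
Index the functions as $g_J$, where $J$ ranges over the $t$-element subsets of $[n]$. The label of $u$ holds:
\begin{enumerate}
\item the number $u$;
\item an $H$-bit description of $g_J$ for every $J$ containing $u$;
\item the string $\bigoplus_{x\in K}g_{K\setminus\{x\}}(u,x)$ for every $(t+1)$-element set $K\subseteq[n]$.
\end{enumerate}
There are $qt/n$ items of the second kind and $q(n-t)/(t+1)$ of the third, which gives the size.

If $v\in J$, the label of $v$ describes $g_J$. Otherwise take the string for $K=J\cup\{v\}$ from the label of $u$. Every term with $x\ne v$ comes from a function whose index contains $v$, so it can be computed from the label of $v$. Removing these terms leaves $g_J(u,v)$.
\end{proof}

\begin{theorem}\label{thm:amortized}
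For $2\le m\le\binom n2$, the amortized size of exact labeling for graphs with $n$ nodes and at most $m$ edges is $\Omega(\sqrt m)$ and $\bigo(\sqrt m\log n)$. For every constant $r\ge2$, the amortized size of $r$-additive labeling for general graphs is $n^{2/3\pm o(1)}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:coding} to the distance functions, with $H=\bigo(m\log n)$, $b=\bigo(\log n)$ and $t=\lfloor n/\sqrt m\rfloor$. Since $t/n\le1/\sqrt m$ and $n/(t+1)\le\sqrt m$, the cost per graph is $\bigo(\sqrt m\log n)$. For the lower bound, let $k=\lfloor\sqrt{2m}\rfloor$. Every graph on $k$ fixed nodes has at most $m$ edges, and the labels of these nodes determine all $q$ such graphs. Hence $kL\ge q\binom k2$.

For additive error, take $\tau$ and $R$ from the proof of Lemma~\ref{lem:hubs}, separately for each graph. Every node stores its distances to $R$. This gives error at most $2$ whenever a shortest path visits a node of degree at least $\tau$. All other shortest paths lie in the subgraph induced by the nodes of smaller degree, which has at most $n\tau$ edges. We label these subgraphs together by the exact scheme above and return the smaller of the two estimates. The cost per graph is $\bigo(n^{2/3}\log^2n)$. The lower bound is Theorem~\ref{thm:additive}.
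\end{proof}

Counting proofs, including those of~\cite{GPPR} and Section~\ref{sec:additive}, give $q$ times their bound for $q$ graphs. By Theorem~\ref{thm:amortized}, no proof with this property can go beyond the exponent $1/2$ for sparse graphs, or beyond $2/3$ for additive error.

Finally, the many instances can be the digits of the weights of a single graph.

\begin{corollary}
Fix $n$ and $2\le m\le\binom n2$. Let $L(W)$ be the optimal size of exact labels for graphs with $n$ nodes, at most $m$ edges and integer weights in $[1,W]$. As $W\to\infty$,
\[
\bigl(\sqrt{m/2}-1-o(1)\bigr)\log W\le L(W)\le\bigl(2\sqrt m+o(1)\bigr)\log W.
\]
\end{corollary}

\begin{proof}
Choose a shortest path for every connected pair. Write the edge set and all these paths into every label, which takes a number of bits independent of $W$. Let $t=\lfloor n/\sqrt m\rfloor$ and $q=\binom nt$, and cut each weight into $q$ digits of $h=\lceil\log(W+1)/q\rceil$ bits. Let $g_i(u,v)$ be the sum of the $i$-th digits along the chosen path, or $0$ if there is no path. These $q$ sums determine $\delta(u,v)$ for connected pairs. Given the paths, Lemma~\ref{lem:coding} applies with $H=mh$ and $b=h+\lceil\log n\rceil$. The size is at most $2\sqrt m\,qh$ plus a term independent of $W$, and $qh\le\log(W+1)+q$.

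For the lower bound, take a complete graph on $k=\lfloor\sqrt{2m}\rfloor$ nodes with weights in $(W/2,W]$. Every edge is a shortest path, so $kL(W)\ge\binom k2\log(W/2)$.
\end{proof}

For sparse graphs, the number $q$ in the last two results is exponential in $\sqrt n\log n$. They determine limiting rates, and do not give short labels for a single graph with small weights.

\end{document}
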